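\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:three}}
\newtheorem*{introC}{Theorem \ref{thm:macro}}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\Cl}{\mathbb C\ell}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}

\title[Almost commuting matrices and macroscopic observables]{The Index of Almost Commuting Matrices and von Neumann's Problem on Macroscopic Observables}
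\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Almost commuting matrices, joint spectrum, connective $K$-theory, macroscopic observables.}
\subjclass[2020]{Primary 15A27; Secondary 19K56, 46L80, 82B10.}

\begin{document}

\begin{abstract}
We determine when tuples of Hermitian matrices with commutators of norm at most $\delta$ lie within $O(\delta^{1/2})$ of commuting tuples, uniformly in the matrix size. The complete obstruction comes from the index of the associated family of Dirac operators. For three matrices it is read off from two eigenvalues of these operators. We also prove that finitely many extensive observables of a quantum system with $N$ sites are within $O(\sqrt N)$ of commuting observables. This is the optimal rate in a problem of von Neumann.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we study the distance from a tuple of matrices to the commuting tuples by means of configurations of joint eigenvalues and an index. For an $n$-tuple $X=(X_1,\dots,X_n)$ of Hermitian matrices put
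\[
\delta(X)=\max_{a,b}\|[X_a,X_b]\|,\qquad d(X)=\inf_Y\max_a\|X_a-Y_a\|,
\]
where $Y$ runs over commuting Hermitian $n$-tuples of the same size and $\|\cdot\|$ is the operator norm.

Rosenthal \cite{Ro} and Halmos \cite{Ha} asked whether almost commuting matrices are close to commuting ones. For Hermitian pairs a dimension-free answer was given by Lin \cite{Li}, and Kachkovskiy--Safarov \cite{KS} proved the sharp estimate $d\le C\delta^{1/2}$. For triples the answer is negative (Voiculescu \cite{Vo}, Davidson \cite{Da}), so the problem becomes that of finding all obstructions. If the tuple approximately satisfies the equations of a fixed two-dimensional space, such as a sphere, the obstruction is $K$-theoretic; see Gong--Lin \cite{GL}, Eilers--Loring--Pedersen \cite{ELP} and, for estimates, Hastings--Loring \cite{HL}. Enders--Shulman \cite{ES} characterized the finite-dimensional spaces for which no obstruction occurs. Here we treat arbitrary tuples, with no equations imposed, at the sharp scale $\delta^{1/2}$.

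Our starting point is Kubota's work on the joint spectral flow \cite{Ku}. Following Segal \cite{Se}, he views a commuting tuple as a configuration of points labelled by vector spaces, and passes to $K$-theory through its Dirac operator. He shows that certain families of Dirac operators come from commuting $n$-tuples exactly when their index lifts to connective $K$-theory, that is, vanishes on the $(n-1)$-skeleton of the base \cite[Section 5]{Ku}. We apply this idea to the family
\[
L_\lambda(X)=\sum_{a=1}^n (X_a-\lambda_a)\otimes c_a,\qquad \lambda\in\R^n,
\]
where the $c_a$ are Clifford generators. The absorption theorems used in \cite{Ku} are not available for matrices, which have only finitely many approximate eigenvectors near each point. We therefore define the index $\ind X$ with coefficients that record these numbers, and replace absorption by a cancellation theorem.

\begin{introA}
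Let $X=(X^\nu)_{\nu\in\mathbb N}$ be a sequence of Hermitian $n$-tuples of arbitrary sizes and norms, with $\sup_\nu\delta(X^\nu)<\infty$. Then $\sup_\nu d(X^\nu)<\infty$ if and only if $\ind X$ vanishes on the $(n-1)$-skeleton of the cubical decomposition of $\R^n$.
\end{introA}

For $n=3$ the criterion is elementary. Take the Pauli matrices for the $c_a$, so that $L_\lambda(X)$ is the spectral localizer studied by Loring \cite{Lo}. If $X$ has size $q$ and $\ell_1(\lambda)\le\dots\le\ell_{2q}(\lambda)$ are the eigenvalues of $L_\lambda(X)$, put
\begin{equation}\label{eq:gamma}
\gamma(X)=\sup_{\lambda\in\R^3}\max\{\ell_q(\lambda),\,-\ell_{q+1}(\lambda),\,0\}.
\end{equation}

\begin{introB}
There is an absolute constant $C$ such that every triple of Hermitian matrices satisfies
\[
\tfrac13\gamma(X)\le d(X)\le C\big(\gamma(X)+\delta(X)^{1/2}\big).
\]
\end{introB}

When $X_3=0$ we have $\gamma(X)=0$, and this is the matrix case of \cite{KS}.

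The oldest question in the subject comes from physics. In his work on the quantum ergodic theorem, von Neumann \cite{vN} assumed that the macroscopic observables of a large system can be replaced by commuting ones. For sums of $N$ local terms, the uncertainty principle forces an error of order $\sqrt N$ in general. Ogata \cite{Og} proved that the error can be made $o(N)$ for sums of copies of fixed one-site observables. Her proof uses classification theory and gives no rate. The best rate known to us is $O(N^{6/7})$, due to Herrera \cite{He}, for one-site observables of qubits. We show that the limit set by the uncertainty principle is attained, also for interacting systems.

Call an operator on $\C^{d_1}\otimes\dots\otimes\C^{d_N}$ a \emph{$k$-local extensive observable} if it has the form $\sum_{|S|\le k}h_S$, where $h_S$ is Hermitian and acts only on the sites in $S$, and $\sum_{S\ni i}\|h_S\|\le1$ for every site $i$.

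\begin{introC}
Every $n$-tuple $X$ of $k$-local extensive observables on $N$ sites satisfies $d(X)\le C_{n,k}\sqrt N$, where $C_{n,k}$ depends only on $n$ and $k$.
\end{introC}

No lattice structure or translation invariance is assumed, and the constant does not depend on the dimensions $d_i$. Example \ref{ex:spin} shows that the order $\sqrt N$ is optimal.

Section \ref{sec:2} represents an almost commuting tuple as a summand of a configuration. Section \ref{sec:3} contains the cancellation theorem, the definition of the index and the proof of Theorem \ref{thm:main}. Triples and macroscopic observables are treated in Section \ref{sec:4}.

\medskip
\noindent{\bf Conventions.}
A \emph{tuple} is an $n$-tuple of Hermitian operators on a finite-dimensional Hilbert space, with $n$ fixed. In Sections \ref{sec:2} and \ref{sec:3}, tuples, operators and multiplicity functions depend on an index $\nu\in\mathbb N$, which we suppress. \emph{All constants and all bounds are uniform in $\nu$.} We write $|\cdot|$ for the Euclidean norm and $B(x,R)=\{y\in\Z^n:|y-x|_\infty\le R\}$. For a function $m$ on $\Z^n$ and a set $T$ we put $m(T)=\sum_{x\in T}m(x)$. The algebra of compact operators is denoted by $\K$.

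\section{Configuration picture of almost commuting tuples}\label{sec:2}

We first introduce an equivalence relation that ignores bounded errors. We then embed a tuple with bounded commutators into a commuting one, keeping track of multiplicities.

\begin{defn}
Let $X$ and $Y$ be tuples on $H$ and $H'$. An operator $T:H\to H'$ is \emph{controlled} if $\|T\|$ and the norms $\|Y_aT-TX_a\|$ are bounded. We write $X\sim Y$ if there is a controlled unitary. For a projection $P$, the compression of $X$ to $PH$ is denoted by $X_P$.
\end{defn}

Sums, products and adjoints of controlled operators are controlled. The number $d(X)$ is bounded exactly when $X\sim Y$ for a commuting tuple $Y$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $T$ is controlled and $T^*T\ge c>0$, then the isometry $T(T^*T)^{-1/2}$ is controlled.
\item If $V$ is a controlled isometry from $X$ to $Y$, then $X\sim Y_{VV^*}$.
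\item If $P,P'$ are controlled projections and $\|P-P'\|\le1/2$, then $X_P\sim X_{P'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $(T^*T)^{-1/2}$ as a Cauchy integral of resolvents over a fixed contour. The inclusion of the range of a controlled projection is controlled, which gives (2). For (3), apply (1) to the invertible operator $P'P:PH\to P'H$.
\end{proof}

A \emph{configuration} is a commuting tuple with joint spectrum in $\Z^n$. Up to unitary equivalence it is determined by its multiplicity function $\mu:\Z^n\to\Z_{\ge0}$, which has finite support. It is then the tuple $D(\mu)$ of coordinate functions on $H(\mu)=\bigoplus_x\C^{\mu(x)}$. Rounding joint eigenvalues shows that every commuting tuple is equivalent to a configuration. An operator between configurations has \emph{propagation at most $R$} if its $(x,y)$-entry vanishes whenever $|x-y|_\infty>R$.

\begin{lem}\label{lem:prop}
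Let $T$ be an operator from a configuration $D$ to a configuration $D'$.
\begin{enumerate}
\item If $T$ has propagation at most $R$, then $\|f(D')T-Tf(D)\|\le C_{n,R}\|T\|$ for every $1$-Lipschitz function $f$ on $\R^n$.
\item If $T$ is controlled and $\varepsilon>0$, there is $T'$ of bounded propagation with $\|T-T'\|\le\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $T=\sum_{y\in B(0,R)}T_y$, where $T_y$ consists of the $(x+y,x)$-entries. The contribution of $T_y$ is at most $|y|\|T\|$.

(2) The periodic function $\xi\mapsto e^{i\xi\cdot D'}Te^{-i\xi\cdot D}$ has bounded Lipschitz constant. Take a Fej\'er mean at $\xi=0$.
\end{proof}

To count approximate joint eigenvectors we use the operator
\[
Q_\lambda=\sum_a(X_a-\lambda_a)^2,
\]
which differs from $L_\lambda(X)^2$ by commutators (compare \cite{CLV}). Let $m_X(\lambda,r)$ be the rank of $1_{[0,r^2]}(Q_\lambda)$. It is the largest dimension of a subspace on which $\sum_a\|(X_a-\lambda_a)\psi\|^2\le r^2\|\psi\|^2$. Hence
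\begin{equation}\label{eq:shift}
m_X(\lambda',r)\le m_X(\lambda,r+|\lambda-\lambda'|),
\end{equation}
and $X\sim Y$ implies $m_Y(\lambda,r)\le m_X(\lambda,r+C)$.

\begin{defn}
Let $G_X$ be the group of sequences of functions $g:\Z^n\to\Z$ for which there are constants $K,r$ with $|g(x)|\le Km_X(x,r)$ for all $x$ and $\nu$.
\end{defn}

By \eqref{eq:shift}, $G_X$ is invariant under translations. For each $\nu$ its elements have finite support.

\begin{prp}\label{prp:dil}
If $\delta(X)$ is bounded, there are a constant $r>0$ and a controlled isometry from $X$ to $D(\mu)$, where $\mu=m_X(\cdot,r)$.
\end{prp}

\begin{proof}
Choose a real $\varphi\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\varphi(s-j)^2=1$. For a Hermitian operator $A$ on $H$ define an isometry
\[
V_A:H\to\ell^2(\Z)\otimes H,\qquad V_A\psi=(\varphi(A-j)\psi)_j.
\]
If $Z$ is the position operator on $\ell^2(\Z)$, then $\|ZV_A-V_AA\|\le1$. Under the Fourier transform $\ell^2(\Z)\cong L^2[0,1]$, Poisson summation gives
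\[
(V_A\psi)(\theta)=\sum_{l\in\Z}\hat\varphi(\theta+l)e^{2\pi i(\theta+l)A}\psi .
\]
Since $\|[e^{isA},B]\|\le|s|\|[A,B]\|$ and $\hat\varphi$ decays rapidly, we obtain $\|(1\otimes B)V_A-V_AB\|\le C\|[A,B]\|$.

Let $V_0=V_{X_n}\cdots V_{X_1}:H\to\ell^2(\Z^n)\otimes H$, each factor acting on $H$. By the two estimates, both $Z_aV_0-V_0X_a$ and $(1\otimes X_a)V_0-V_0X_a$ are bounded. Subtracting them, we find a constant $C>0$ with
\[
\sum_x\langle Q_x(V_0\psi)_x,(V_0\psi)_x\rangle\le C^2\|\psi\|^2.
\]
Put $r=2C$ and $\Pi=\bigoplus_x1_{[0,r^2]}(Q_x)$. Then $\|(1-\Pi)V_0\|\le1/2$. The tuple $Z$ commutes with $\Pi$ and restricts to $D(\mu)$ on its range. Thus $\Pi V_0$ is controlled and bounded below, and Lemma \ref{lem:basic}(1) applies.
\end{proof}

\section{The index of an almost commuting tuple}\label{sec:3}

$K$-theory detects equivalence only after a configuration has been added. We first show that a configuration with multiplicity function in $G_X$ can be removed again. We then construct a $K$-group in which only these configurations occur.

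\subsection{A cancellation theorem}

The origin plays the role of the base point in Segal's configuration spaces: no restriction is placed on the multiplicity there.

\begin{thm}\label{thm:cancel}
Suppose that $X\oplus D(\mu)\sim D(\mu')$ and that there are constants $K,r$ with $\mu(x)\le Km_X(x,r)$ for all $x\ne0$. Then $d(X)$ is bounded.
\end{thm}

We will cut $\Z^n$ into cells along walls that carry little multiplicity. The part of $D(\mu)$ on the walls is then rotated into approximate eigenvectors of $X$ inside the cells. This last step is a controlled form of the usual stable range argument for vector bundles.

\begin{proof}
Write $D'=D(\mu')$ and $m=m_X(\cdot,r)$, and fix $\varepsilon=1/100$. The given unitary restricts to controlled isometries $V:H\to H(\mu')$ and $W:H(\mu)\to H(\mu')$ with complementary ranges. In particular $X\sim D'_{1-WW^*}$. By Lemma \ref{lem:prop} there are an integer $R$ and an operator $W'$ of propagation at most $R$ with $\|W-W'\|\le\varepsilon$.

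Let $H_x$ be the range of $1_{[0,r^2]}(Q_x)$, and let $p_x$ be the spectral projection of $D'$ for $B(x,R)$. For $\psi\in H_x$ we have $\sum_a\|(D'_a-x_a)V\psi\|^2\le(r+C)^2\|\psi\|^2$. After increasing $R$, it follows that $\|(1-p_x)V\psi\|\le\varepsilon\|\psi\|$. Since $W^*V=0$, the space $E_x=p_xVH_x$ satisfies
\begin{equation}\label{eq:Ex}
\dim E_x=m(x),\qquad \|W'^*\xi\|\le3\varepsilon\|\xi\|\quad(\xi\in E_x).
\end{equation}

\emph{Step 1: the cells.} Choose $\eta\in(0,1)$ with $K\eta/(1-\eta)\le(8R+1)^{-n}$, and an integer $L\ge R$ with
\[
7^n(7^n+1)(2R+1)/L\le\eta.
\]
Divide $\Z^n$ into the boxes $y+\{0,\dots,L-1\}^n$, $y\in L\Z^n$. For such $y$ and $\rho\in\{L,\dots,2L-1\}$ put
\[
S_y(\rho)=\{x\in\Z^n:\rho-R\le|x-y|_\infty\le\rho+R\}\subset B(y,3L).
\]
A given point lies in $S_y(\rho)$ for at most $2R+1$ values of $\rho$, and $B(y,3L)$ meets $7^n$ boxes. Averaging over $\rho$, we find $\rho_y$ such that $S_y=S_y(\rho_y)$ satisfies
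\[
1_{S_y}(0)+\sum_{T}\frac{m(S_y\cap T)}{m(T)}\le\frac{(7^n+1)(2R+1)}{L}\le7^{-n}\eta,
\]
where $T$ runs over the boxes with $m(T)>0$. Let $\Sigma=\bigcup_yS_y$. Each box meets at most $7^n$ of the sets $S_y$. Therefore
\begin{equation}\label{eq:wall}
0\notin\Sigma,\qquad m(\Sigma\cap T)\le\eta\,m(T)\quad\text{for every union $T$ of boxes}.
\end{equation}
Say that two points are in the same \emph{cell} if they belong to the same cubes $B(y,\rho_y)$. These cubes cover $\Z^n$, so the cells have $|\cdot|_\infty$-diameter at most $4L$. If $x\notin\Sigma$, then $B(x,R)$ lies in one cell.

\emph{Step 2: a matching.} Go through the points $x\notin\Sigma$ with $m(x)>0$ in order of decreasing $m(x)$. Select a point if its $|\cdot|_\infty$-distance from all points selected earlier exceeds $4R$, and let $\Lambda$ be the selected set. For every point $x$ considered there is $x'\in\Lambda\cap B(x,4R)$ with $m(x')\ge m(x)$. Let $T$ be a union of boxes and $T^+$ its $4R$-neighbourhood. By \eqref{eq:wall},
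\[
\mu(\Sigma\cap T)\le\frac{K\eta}{1-\eta}\,m(T\setminus\Sigma)\le\frac{m(T\setminus\Sigma)}{(8R+1)^n}\le m(\Lambda\cap T^+).
\]
Fix orthonormal bases of the spaces $E_x$, $x\in\Lambda$. By Hall's marriage theorem, the standard basis vectors of $H(\mu)$ located in $\Sigma$ can be sent injectively to vectors of these bases, in such a way that a vector located in a box $T$ goes into some $E_x$ with $x\in T^+$.

The spaces $E_x$, $x\in\Lambda$, are mutually orthogonal. So we have defined a partial isometry $U:H(\mu)\to H(\mu')$ of propagation at most $L+5R$, whose initial projection is $s=1_\Sigma(D(\mu))$. The spaces $W'^*E_x$ are supported in the disjoint cubes $B(x,2R)$. Hence \eqref{eq:Ex} gives $\|W'^*U\|\le3\varepsilon$, and $\|W^*U\|\le4\varepsilon$.

\emph{Step 3: the rotation.} For $0\le\theta\le\pi/2$ put
\[
T_\theta=W'(1-s)+\cos\theta\,W's+\sin\theta\,U.
\]
If $W'$ is replaced by $W$, the resulting operator $\tilde T_\theta$ satisfies $\|\tilde T_\theta^*\tilde T_\theta-1\|\le8\varepsilon$. Since $\|T_\theta-\tilde T_\theta\|\le\varepsilon$, we get $T_\theta^*T_\theta\ge1/2$. By Lemmas \ref{lem:prop}(1) and \ref{lem:basic}(1), the range projections $P_\theta=T_\theta(T_\theta^*T_\theta)^{-1}T_\theta^*$ are controlled. They are Lipschitz in $\theta$ with an absolute constant, and $\|P_0-WW^*\|\le1/2$. A bounded number of applications of Lemma \ref{lem:basic}(3) gives $X\sim D'_{1-P_{\pi/2}}$.

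Finally, $T_{\pi/2}$ sends each basis vector to a vector supported in some $B(x,R)$ with $x\notin\Sigma$, hence in one cell. Thus $P_{\pi/2}$ commutes with the spectral projection of every cell. Let $D''$ be obtained from $D'$ by collapsing each cell to one of its points. Then $D''_{1-P_{\pi/2}}$ is a commuting tuple within $4L$ of $D'_{1-P_{\pi/2}}$.
\end{proof}

\subsection{Definition of the index and the obstruction theorem}\label{sec:3.2}

From now on $\delta(X)$ is bounded. Let $I_0$ be the algebra of bounded functions $a:\mathbb N\times\Z^n\to\K$ with $\rank a\in G_X$, and let $I$ be its norm closure. The projections $e\in I_0$ form a directed set, and $I_0$ is the union of the algebras $eIe$. Each of these is a full direct product of matrix algebras. Consequently
\begin{equation}\label{eq:KI}
K_1(I)=0,\qquad \rank:K_0(I)\xrightarrow{\ \cong\ }G_X .
\end{equation}

For each $\nu$, the algebra $I$ acts diagonally on $\cH=\ell^2(\Z^n)\otimes\ell^2$. Let $U_y$ be the translations and $Z$ the position tuple on $\cH$. We obtain a representation of
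\[
A=I\rtimes\Z^n
\]
by sequences of operators on $\cH$. It is faithful, because it is faithful on $I$ and the unitaries $e^{i\xi\cdot Z}$ implement the dual action. The algebra $A$ is a version of the Roe algebra with prescribed local ranks; for Roe algebras as a source of obstructions to localized bases, see \cite{LT}.

For a projection $e\in I_0$, the tuple $Z$ restricts to the configuration $D(\rank e)$ on $e\cH$. By Lemma \ref{lem:prop}, $eAe$ is the closure of the controlled operators on this configuration. Take a controlled isometry $V$ from $X$ to such a configuration, as provided by Proposition \ref{prp:dil}, and put
\[
P=VV^*,\qquad [X]=[P]\in K_0(A).
\]
If $V'$ is another choice, then $V'V^*$ is controlled and lies in $A$. So $[X]$ is well defined.

\begin{prp}\label{prp:K0}
The number $d(X)$ is bounded if and only if $[X]$ lies in the image of $K_0(I)\to K_0(A)$.
\end{prp}

\begin{proof}
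If $X\sim D(\mu)$, then $\mu\le m_X(\cdot,C)$, so $\mu\in G_X$. We may take $V$ to be unitary, and then $P\in I_0$.

Conversely, let $[P]=[e_1]-[e_2]$ with projections $e_1,e_2\in I_0$. Since $A$ is the inductive limit of the unital algebras $eAe$, this equality holds in $K_0(eAe)$ for some $e$. Hence, for some $l$, there is a partial isometry $v$ over $eAe$ from
\[
P_1=P\oplus e_2\oplus e^{\oplus l}\quad\text{to}\quad P_2=e_1\oplus e^{\oplus l}.
\]
Choose a controlled $T$ with $\|T-v\|\le1/2$. Then $P_2TP_1$ is a controlled bijection between the ranges, and its inverse has norm at most $2$. By Lemma \ref{lem:basic},
\[
X\oplus D(\rank e_2+l\rank e)\sim D(\rank e_1+l\rank e).
\]
Now apply Theorem \ref{thm:cancel}.
\end{proof}

Next we pass to the family of Dirac operators. Tile $\R^n$ by the unit cubes centred at the lattice points, and let $Y^p$ be the $p$-skeleton. For $Y=Y^p$ or $Y=Y^p\setminus Y^{p-1}$ put
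\[
M(Y)=C_0(Y,I)\rtimes\Z^n,
\]
with the diagonal action. Since $\Z^n$ permutes the open cells freely,
\begin{equation}\label{eq:cells}
M(Y^p\setminus Y^{p-1})\cong\big(C_0(\R^p)\otimes I\otimes\K\big)^{\oplus\binom np}.
\end{equation}
We regard elements of $M(Y)$ as sequences of functions $Y\to\mathbb B(\cH)$. At $\lambda\in Y$, an element $h\in C_0(Y,I)$ acts as the diagonal operator $x\mapsto h(x-\lambda)(x)$, and $y\in\Z^n$ acts as $U_y$. This representation is faithful for the same reason as before. Elements of $A$ act as multipliers that are constant in $\lambda$.

For closed $Y$, let $\mathcal B(Y)$ be the $C^*$-algebra of all bounded, uniformly equicontinuous sequences of functions $Y\to\mathbb B(\cH)$.

\begin{lem}\label{lem:her}
For closed $Y$, the subalgebra $M(Y)\subset\mathcal B(Y)$ is hereditary.
\end{lem}

\begin{proof}
The elements $faU_y$ with $f\in C_c(Y)$ and $a\in I_0$ span a dense subspace of $M(Y)$. Let $F=F_1BF_2$, where $F_1,F_2$ are of this form and $B\in\mathcal B(Y)$. There are a constant $R$ and a projection $e\in I_0$ such that $F(\lambda)$ is supported on both sides by $e\,1_{B(\lambda,R)}(Z)$. Put $h_y(v)(x)=F(x-v)_{x,x-y}$. Then $h_y\in C_c(Y,I)$, only finitely many $h_y$ are nonzero, and $F=\sum_yh_yU_y\in M(Y)$.
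\end{proof}

Let $\Cl_n$ be the complex Clifford algebra with self-adjoint generators $c_a$, and put $b(t)=t(1+t^2)^{-1/2}$. We use Kasparov's theorem \cite[Section 5]{Ka} that the Bott element of $KK^{\Z^n}(\C,C_0(\R^n)\otimes\Cl_n)$, given by the function $v\mapsto b(\sum_a v_ac_a)$, is invertible. Tensoring with $I$ and applying descent gives an isomorphism
\[
\beta:K_0(A)\xrightarrow{\ \cong\ }K_0(M(\R^n)\otimes\Cl_n)\cong K_n(M(\R^n)).
\]
Although $I$ is not separable, it is the directed union of its separable invariant subalgebras, and both sides commute with this limit. In our representation the Bott operator is $b(L_\lambda(Z))$. Thus $\beta[P]$ is the class of $Pb(L_\lambda(Z))P$ on the module $PM(\R^n)\otimes\Cl_n$.

\begin{defn}
The \emph{index} of $X$ is $\ind X=\beta[X]\in K_n(M(\R^n))$.
\end{defn}

The next lemma says that this is the index of the family $\{L_\lambda(X)\}$.

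\begin{lem}\label{lem:dirac}
The functions $Vf(L_\lambda(X))V^*$, for $f\in C_0(\R)$, and the function
\[
Pb(L_\lambda(Z))P-Vb(L_\lambda(X))V^*
\]
belong to $M(\R^n)\otimes\Cl_n$.
\end{lem}

\begin{proof}
Write $M=M(\R^n)\otimes\Cl_n$ and $L'=L_\lambda(X)$. Let $L$ be the restriction of $L_\lambda(Z)$ to the configuration $e\cH$ into which $V$ maps. Its resolvents, extended by zero, lie in $M$. The operator $B=LV-VL'$ is bounded and independent of $\lambda$, and
\[
V(L'+i)^{-1}=(L+i)^{-1}\big(V+B(L'+i)^{-1}\big).
\]
Multiplying by the adjoint and using Lemma \ref{lem:her}, we get $V(1+L'^2)^{-1}V^*\in M$. Every $f\in C_c(\R)$ is $(1+t^2)^{-1}g(t)(1+t^2)^{-1}$ with $g\in C_c(\R)$. So the first assertion follows from Lemma \ref{lem:her} and density.

With $\kappa=(1+t^2)^{1/2}$, the resolvent identity gives
\[
b(L)V-Vb(L')=-\frac1\pi\sum_\pm\int_0^\infty(L\pm i\kappa)^{-1}B(L'\pm i\kappa)^{-1}\,dt .
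\]
After multiplication by $V^*$ on the right, the integrand lies in $M$ by the first assertion and Lemma \ref{lem:her}. Its norm is at most $\|B\|\kappa^{-2}$, so the integral lies in $M$. Multiplying by $P$ on the left finishes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a sequence of Hermitian $n$-tuples with $\delta(X)$ bounded. The following are equivalent.
\begin{enumerate}
\item $d(X)$ is bounded.
\item $\ind X$ lies in the image of $K_n(M(\R^n\setminus Y^{n-1}))\to K_n(M(\R^n))$.
\item $\ind X$ restricts to zero in $K_n(M(Y^{n-1}))$.
\end{enumerate}
\end{thm}

\begin{proof}
Conditions (2) and (3) are equivalent by exactness. The composite of $K_0(I)\to K_0(A)$ with $\beta$ is the ordinary Bott isomorphism $K_0(I)\cong K_n(C_0(\R^n,I))$, followed by the map induced by the inclusion into $M(\R^n)$. Let $O=(-\frac12,\frac12)^n$. Both inclusions
\[
C_0(O,I)\subset C_0(\R^n,I),\qquad C_0(O,I)\subset M(\R^n\setminus Y^{n-1})\cong C_0(O,I)\otimes\K
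\]
induce isomorphisms in $K$-theory. Hence $\beta$ carries the image of $K_0(I)$ onto the image in (2). Since $\beta$ is injective, Proposition \ref{prp:K0} shows that (1) and (2) are equivalent.
\end{proof}

\section{Applications}\label{sec:4}

We now show that the obstruction vanishes in two situations. For triples we compute it. For macroscopic observables we contract the joint spectrum to a point.

\subsection{Three almost commuting matrices}

\begin{thm}\label{thm:three}
There is an absolute constant $C$ such that every triple of Hermitian matrices satisfies
\[
\tfrac13\gamma(X)\le d(X)\le C\big(\gamma(X)+\delta(X)^{1/2}\big),
\]
where $\gamma$ is defined by \eqref{eq:gamma}.
\end{thm}

\begin{proof}
If $X'$ is a commuting triple, the eigenvalues of $L_\lambda(X')$ are $\pm|x-\lambda|$, where $x$ runs over the joint eigenvalues. So $\gamma(X')=0$, and Weyl's perturbation inequality gives the lower bound.

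Suppose that the upper bound fails. All three quantities are homogeneous of degree one. Hence there is a sequence of triples with $\gamma(X)\le1$, $\delta(X)\le1$ and $d(X)\to\infty$. We derive a contradiction by verifying condition (3) of Theorem \ref{thm:main}. By \eqref{eq:KI} and \eqref{eq:cells} we have $K_1(M(Y^2\setminus Y^1))=0$. So it is enough to show that $\ind X$ vanishes in $K_1(M(Y^1))$.

Identify $H$ with $P\cH$, and $\Cl_3$ with $M_2(\C)\otimes\Cl_1$ by means of the Pauli matrices. Write $M_P(Y)=PM(Y)P\otimes M_2(\C)$ and $\chi=(1+b)/2$. By Lemma \ref{lem:dirac}, the restriction of $\ind X$ is, up to sign, the class of the unitary $\exp(2\pi ia)$, where $a(\lambda)=\chi(L_\lambda(X))$. This class does not change if we add a self-adjoint element of $M_P(Y^1)$ to $a$.

Let $q=\dim H$. At each vertex $\lambda\in Y^0$ choose an orthonormal eigenbasis of $L_\lambda(X)$, and let $p(\lambda)$ project onto the eigenvectors belonging to $\ell_{q+1},\dots,\ell_{2q}$. Since $\gamma(X)\le1$, this projection agrees with $1_{(0,\infty)}(L_\lambda(X))$ on all eigenvectors with eigenvalue outside $[-1,1]$. Thus
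\[
(a(\lambda)-p(\lambda))^2\le f(L_\lambda(X))
\]
for a fixed $f\in C_0(\R)$. Lemmas \ref{lem:her} and \ref{lem:dirac} give $a-p\in M_P(Y^0)$. Lift this element to a self-adjoint element of $M_P(Y^1)$ and subtract the lift from $a$. We may then assume that $a=p$ at every vertex.

Now $\exp(2\pi ia)$ equals $1$ on $Y^0$, so it defines a class in $K_1(M(Y^1\setminus Y^0))\cong G_X^3$. By \eqref{eq:KI} and \eqref{eq:cells}, this class is determined by the winding numbers of the determinant along the edges. On an edge from $\lambda$ to $\lambda'$ the winding number is
\[
\Tr a(\lambda')-\Tr a(\lambda)=q-q=0.
\]
So the class vanishes.
\end{proof}

As a special case, the theorem of Hastings--Loring \cite{HL} on the sphere holds with the exponent $1/2$.

\begin{cor}
Let $0<\delta\le1/16$. Suppose that $\delta(X)\le\delta$, that $\|X_1^2+X_2^2+X_3^2-1\|\le\delta$, and that $L_0(X)$ has signature zero. Then $d(X)\le C\delta^{1/2}$.
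\end{cor}

\begin{proof}
If $\big||\lambda|-1\big|\ge3\delta^{1/2}$, then $Q_\lambda\ge4\delta$ and $L_\lambda(X)^2\ge Q_\lambda-3\delta>0$. This region has two components, one containing $0$ and one unbounded, and the signature is zero on both. Every point is within $3\delta^{1/2}$ of the region, and the eigenvalues of $L_\lambda(X)$ are $1$-Lipschitz in $\lambda$. Hence $\gamma(X)\le3\delta^{1/2}$.
\end{proof}

\subsection{Macroscopic observables}

\begin{thm}\label{thm:macro}
Every $n$-tuple $X$ of $k$-local extensive observables on $N$ sites satisfies $d(X)\le C_{n,k}\sqrt N$, where $C_{n,k}$ depends only on $n$ and $k$.
\end{thm}

As in \cite{Og}, the underlying fact is that multiplicities grow towards the tracial mean. We need this growth on the scale $\sqrt N$. We obtain it from depolarizing noise, in the spirit of small-set expansion on the discrete cube \cite{KKL}.

Let $\tau$ be the normalized trace on $H=\bigotimes_i\C^{d_i}$, and put $\langle B,A\rangle=\tau(B^*A)$ and $\|A\|_2^2=\langle A,A\rangle$. Let $E_i$ be the $\tau$-preserving conditional expectation onto the operators that act trivially on site $i$. The maps $E_i$ and $E_i^\perp=1-E_i$ are commuting orthogonal projections. Put
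\[
\Delta=\sum_iE_i^\perp,\qquad \Phi_s=e^{-s\Delta}=\prod_i\Phi_s^{(i)},\qquad \Phi_s^{(i)}=e^{-s}\,\mathrm{id}+(1-e^{-s})E_i .
\]
For $s\ge0$ the map $\Phi_s$ is unital, positive and symmetric with respect to $\tau$. An operator has \emph{degree at most $\ell$} if it is a sum of operators each acting on at most $\ell$ sites. These operators form the spectral subspace of $\Delta$ for $[0,\ell]$.

We begin with a reduction. Expand each local term by $1=\prod_{i\in S}(E_i+E_i^\perp)$. This writes a $k$-local extensive observable as a scalar plus $k$ eigenvectors of $\Delta$, each of which is $4^k$ times a $k$-local extensive observable. It suffices to approximate these $nk$ components by commuting operators. After renaming $n$ and rescaling, we may therefore assume that
\begin{equation}\label{eq:homog}
X_a=\frac1{\sqrt N}\sum_{|S|=w_a}h_{a,S},\qquad E_ih_{a,S}=0\ \ (i\in S),\qquad\sum_{S\ni i}\|h_{a,S}\|\le1,
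\end{equation}
with fixed weights $1\le w_a\le k$. Then $\delta(X)\le2k$ and $\Phi_sX_a=e^{-sw_a}X_a$. We must show that $d(X)$ is bounded along every sequence of such tuples. Write $w=\mathrm{diag}(w_1,\dots,w_n)$.

\begin{lem}\label{lem:noise}
Let $X$ be as in \eqref{eq:homog}.
\begin{enumerate}
\item $\Phi_s(Q_{e^{-sw}x})\le Q_x+n$ for all $x\in\R^n$ and $s\ge0$.
\item If $A$ has degree at most $\ell$, then $X_aA$ has degree at most $\ell+k$, and $\|X_aA\|_2\le2\sqrt{\ell+k}\,\|A\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Y=Y'+g$, where $Y'$ and $g$ are Hermitian and $Y'$ acts trivially on site $i$. The bimodule property of $E_i$ gives
\[
\Phi_s^{(i)}(Y^2)-(\Phi_s^{(i)}Y)^2=\Phi_s^{(i)}(g^2)-(\Phi_s^{(i)}g)^2\le\|g\|^2.
\]
Apply this to $Y=\Phi_s^{(i-1)}\cdots\Phi_s^{(1)}(X_a-t)$ for $t\in\R$, taking for $g$ the sum of the terms with $i\in S$. Then $\|g\|^2\le1/N$. Induction on $i$ yields
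\[
\Phi_s((X_a-t)^2)\le(e^{-sw_a}X_a-t)^2+1.
\]
Take $t=e^{-sw_a}x_a$ and sum over $a$.

(2) The statement on the degree is clear. Grouping the terms according to $\min S$, write $X_a=N^{-1/2}\sum_ig_i$ with $\|g_i\|\le1$ and $E_ig_i=0$. Since $E_i(g_iE_iA)=0$, for every $B$ we have
\[
\langle B,g_iA\rangle=\langle E_i^\perp B,g_iA\rangle+\langle E_iB,g_iE_i^\perp A\rangle .
\]
Summing over $i$ and using the Cauchy--Schwarz inequality,
\[
|\langle B,X_aA\rangle|\le\langle B,\Delta B\rangle^{1/2}\|A\|_2+\|B\|_2\langle A,\Delta A\rangle^{1/2}.
\]
Now take $B=X_aA$.
\end{proof}

\begin{prp}\label{prp:growth}
For every $r>0$ there are $r',C,c>0$, depending only on $n$, $k$ and $r$, such that every tuple of the form \eqref{eq:homog} satisfies
\[
m_X(x,r)\le C\exp\big(-c\min(s,1)|x|^2\big)\,m_X(e^{-sw}x,r')\qquad(x\in\R^n,\ s\ge0).
\]
\end{prp}

\begin{proof}
Put $r'^2=2(r^2+n)$, $\Pi=1_{[0,r^2]}(Q_x)$ and $\Pi'=1_{[0,r'^2]}(Q_{e^{-sw}x})$. Since $1-\Pi'\le r'^{-2}Q_{e^{-sw}x}$, Lemma \ref{lem:noise}(1) gives
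\begin{equation}\label{eq:half}
\tau(\Pi\,\Phi_s\Pi')\ge\tfrac12\tau(\Pi).
\end{equation}
In particular $\tau(\Pi)\le2\tau(\Pi')$. This proves the assertion for $|x|_\infty<8r$.

Otherwise choose $a$ with $u=|x_a|=|x|_\infty\ge8r$. Let $\Theta=1_{[u/2,\infty)}(|X_a|)$ and $B=\Theta\Pi$. Then $\|(1-\Theta)\Pi\|\le2r/u\le1/4$, and so $\tau(|\Pi-B|)\le\tau(\Pi)/4$. By \eqref{eq:half},
\begin{equation}\label{eq:quarter}
\tfrac14\tau(\Pi)\le|\tau(B\,\Phi_s\Pi')|\le\|\Phi_sB\|_2\,\tau(\Pi')^{1/2}.
\end{equation}
Let $p=\lfloor u^2/(128k)\rfloor$. If $A$ has degree at most $kp$, then $p$ applications of Lemma \ref{lem:noise}(2) give
\[
\|\Theta A\|_2\le(2/u)^p\|X_a^pA\|_2\le(32kp/u^2)^{p/2}\|A\|_2\le2^{-p}\|A\|_2 .
\]
As $\langle A,B\rangle=\langle\Theta A,B\rangle$, the component of $B$ of degree at most $kp$ has norm at most $2^{-p}\|B\|_2$. On the orthogonal complement, $\Phi_s$ has norm at most $e^{-skp}$. Hence
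\[
\|\Phi_sB\|_2\le(2^{-p}+e^{-skp})\,\tau(\Pi)^{1/2}.
\]
Together with \eqref{eq:quarter} this gives $\tau(\Pi)\le64\,e^{-\min(s,1)p}\,\tau(\Pi')$. It remains to note that $p\ge|x|^2/(128kn)-1$.
\end{proof}

We now move the configuration of Proposition \ref{prp:dil} to the origin in steps of bounded length. The argument is a finite Eilenberg swindle, related to the absorption theorem of Davidson \cite{Da}. Proposition \ref{prp:growth} ensures that the added summand can be cancelled.

\begin{proof}[Proof of Theorem \ref{thm:macro}]
Let $X$ be a sequence of tuples of the form \eqref{eq:homog}. Put $\rho(x)=(\sum_aw_ax_a^2)^{1/2}$, and let $f_t:\R^n\to\R^n$ be the flow of
\[
\dot x=-\nabla\rho(x)=-wx/\rho(x),
\]
stopped at the origin. Since $\rho$ is convex, each $f_t$ is $1$-Lipschitz. The speed lies between $1$ and $\sqrt k$, and $\dot\rho\le-1$. If $f_t(x)\ne0$, then $t<\rho(x)\le\sqrt k|x|$, and $f_t(x)=e^{-sw}x$ with $s\ge t/\rho(x)$.

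Let $V$ be a controlled isometry from $X$ to $D=D(\mu)$, where $\mu=m_X(\cdot,r)$. By Proposition \ref{prp:growth}, with a new constant $c>0$,
\begin{equation}\label{eq:decay}
\mu(x)\le Ce^{-ct|x|}\,m_X(f_t(x),r')\qquad\text{whenever }f_t(x)\neq0 .
\end{equation}
Choose a self-adjoint $P'$ of bounded propagation with $\|P'-VV^*\|\le1/4$, and let $P=1_{(1/2,\infty)}(P')$. By Lemma \ref{lem:prop}(1) and the Cauchy integral formula, $\|[f(D),P]\|\le C$ for all $1$-Lipschitz functions $f$. Since $\|P-VV^*\|\le1/2$, Lemma \ref{lem:basic} gives $X\sim D_P$.

Choose $J$, depending on $\nu$, such that $f_J$ vanishes on the support of $\mu$. Put
\[
A_j=f_j(D)_P,\qquad B_j=f_j(D)_{1-P},\qquad Y=\bigoplus_{j=1}^Jf_j(D).
\]
The tuple $Y$ is commuting and $A_J=0$. The differences $f_j(D)-A_j\oplus B_j$ and $A_j-A_{j-1}$ are bounded uniformly in $j$ and $\nu$. The norm of a direct sum is the maximum of the norms, so
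\[
X\oplus Y\ \sim\ A_0\oplus\bigoplus_{j=1}^J(B_j\oplus A_j)\ =\ \bigoplus_{j=1}^J(A_{j-1}\oplus B_j)\oplus A_J\ \sim\ Y\oplus0 .
\]
Round the joint eigenvalues of $Y$ to nearest lattice points, and let $\mu_Y$ be the resulting multiplicity function. For $y\ne0$, \eqref{eq:decay} and \eqref{eq:shift} give
\[
\mu_Y(y)\le C\Big(\sum_{x\in\Z^n\setminus\{0\}}\sum_{j\ge1}e^{-cj|x|}\Big)\,m_X(y,r'+\sqrt n).
\]
The double sum converges. Thus Theorem \ref{thm:cancel} applies to $X\oplus D(\mu_Y)$, and $d(X)$ is bounded.
\end{proof}

We close with the standard example showing that the rate cannot be improved.

\begin{exmp}\label{ex:spin}
Let $X_a=\sum_{i=1}^N\sigma_a^{(i)}$, $a=1,2,3$, be the sums of the Pauli matrices of $N$ qubits. Then $[X_1,X_2]=2iX_3$, and the largest eigenvalue of $X_3$ is $N$. A commuting triple within $\varepsilon$ of $X$ has a unit joint eigenvector $\psi$ whose eigenvalue $y$ satisfies $y_3\ge N-\varepsilon$. Since $\|(X_a-y_a)\psi\|\le\varepsilon$,
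\[
N-2\varepsilon\le\langle X_3\psi,\psi\rangle\le\|(X_1-y_1)\psi\|\,\|(X_2-y_2)\psi\|\le\varepsilon^2 .
\]
Hence $d(X)\ge\sqrt{N+1}-1$.
\end{exmp}

\end{document}
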